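\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\RH}{\widehat{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\title{Multicolor size-Ramsey numbers are exponential\\ in the average degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\RH_r(H)$ be the least number of edges in a graph that contains a monochromatic copy of $H$ however its edges are colored with $r$ colors. DeBiasio proved that $\RH_r(H)=\Omega(r^2m)$ for every large connected graph $H$ with $m$ edges other than a star. We show that the right universal exponent of $r$ is about half the average degree. There is an absolute constant $c>0$ such that every connected graph $H$ with $m$ edges and average degree $d\geq 2$ satisfies $\RH_r(H)\geq (cr)^{d/2}m$. Complete bipartite graphs show that the exponent cannot be raised beyond $d/2+1$.

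We also prove that $\RH_r(H)\geq (r-1)^{(1/4-o(1))d}m$ for every graph $H$, connected or not, and every $r\geq 3$. Thus the least possible value of $\RH_r(H)/m$ is $r^{\Theta(d)}$. Erd\H{o}s asked whether this ratio must be superlinear in $d$ when $r=2$. Our results answer his question in its strongest, exponential, form for every larger number of colors.
\end{abstract}

\section{Introduction}

Erd\H{o}s, Faudree, Rousseau, and Schelp \cite{EFRS} introduced the problem of finding Ramsey graphs with as few edges as possible. For a graph $H$ and an integer $r\geq 2$, the \emph{size-Ramsey number} $\RH_r(H)$ is the least value of $e(G)$ over the graphs $G$ that have no $r$-edge-coloring free of monochromatic copies of $H$. If $H$ has $m$ edges, then $\RH_r(H)\geq m$. This paper is about how much larger than $m$ the size-Ramsey number is forced to be.

For sparse graphs the dependence on $r$ is fairly well understood. Dudek and Pra{\l}at \cite{DP} showed that a long path with $m$ edges has size-Ramsey number $\Omega(r^2m)$, and Beke, Li, and Sahasrabudhe \cite{BLS} found the exact order, $\Theta(r^2(\log r)m)$. Krivelevich \cite{K} obtained a lower bound of order $r^2m$ for connected graphs with large vertex cover number. DeBiasio \cite{D} then proved that
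\begin{equation}\label{eq:deb}
\RH_r(H)>\frac{r^2}{72}m
\end{equation}
for every connected non-star graph $H$ with $m\geq m_0(r)$ edges.

The bound \eqref{eq:deb} takes no account of the density of $H$, and one expects denser graphs to need far larger hosts. Erd\H{o}s asked whether, for graphs of average degree $d$, the ratio $\RH_2(H)/m$ must grow faster than linearly in $d$ (see \cite[Problem 911]{Bl}). Exponential growth is known for special families. For complete bipartite graphs, Erd\H{o}s and Rousseau \cite{ER} proved that $\RH_2(K_{k,t})=\Omega(kt2^k)$ when $k\leq t$, and Conlon, Fox, and Wigderson \cite{CFW} determined the order of magnitude when $t=\Omega(k\log k)$. For regular graphs and at least three colors, an exponential bound follows from a routine use of the local lemma. These arguments rely on the degrees or on the exact structure of $H$.

We prove lower bounds that are exponential in $d$ with no assumption of this kind. The first is for connected graphs.

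\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ such that for all $r\geq 2$, every connected graph $H$ with $m$ edges and average degree $d\geq 2$ satisfies
\[\RH_r(H)\geq (cr)^{d/2}m.\]
\end{theorem}

For large $r$ this improves on \eqref{eq:deb} whenever $d>4$, and it does not require $m$ to be large. It has no content unless $r>1/c$. The second bound applies from three colors on, and to disconnected graphs as well.

\begin{theorem}\label{thm2}
There is an absolute constant $c>0$ such that for all $r\geq 3$, every graph $H$ with $m$ edges and average degree $d\geq 2$ satisfies
\[\RH_r(H)\geq \frac{c}{d^2}(r-1)^{(d-2)/4}m.\]
\end{theorem}

The counting argument of \cite{EFRS} gives $\RH_r(K_{k,t})\leq 2kr^{k+1}e(K_{k,t})$ (see Proposition \ref{prop:upper}), and the average degree of $K_{k,t}$ tends to $2k$ as $t\to\infty$. So the exponent in Theorem \ref{thm1} is within $1$ of the best possible. To summarize the situation, let $f_r(d)$ be the infimum of $\RH_r(H)/e(H)$ over all graphs $H$ of average degree at least $d$, and let $f^*_r(d)$ be the same infimum over connected graphs.

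\begin{corollary}\label{cor}
There is an absolute constant $d_0$ such that for all $r\geq 3$ and $d\geq d_0$,
\[r^{d/8}\leq f_r(d)\leq f_r^*(d)\leq (d+2)r^{d/2+2}.\]
Moreover, $f^*_r(d)=r^{(1/2+o(1))d}$ as $r$ and $d$ tend to infinity.
\end{corollary}

Our proofs use the third color in an essential way, and we obtain nothing for $r=2$. We return to this in Section \ref{sec:con}.

As in the work of Beck \cite{B}, Krivelevich \cite{K}, and DeBiasio \cite{D}, we begin by splitting the host according to degree. The real difficulty lies with the edges between the low-degree and the high-degree vertices. In the model case, $H$ has a large class $A$ of vertices of degree $k$ and a much smaller class $B$. A host vertex of degree $L$ is a common neighbor of $\binom{L}{k}$ different $k$-sets. So even in a small host, the $k$-sets used by a copy of $H$ may each have far more than $r^k$ common neighbors, and a uniformly random coloring need not destroy the copy.

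Lemma \ref{lem:main} overcomes this with two different colorings. If the vertices of $A$ have very many distinct neighborhoods, we mark a sparse random family of $k$-sets in the host and remove all of their common neighbors. If they have few, then there are few ways to place $B$. In that case we give the low-degree vertices random labels and color each edge according to its high-degree end and the label of its low-degree end. Pulling back a coloring along a labeling is an old idea; see, for instance, Graham, R\"odl, and Ruci\'nski \cite{GRR} and Kang and Perarnau \cite{KP}.

\section{Notation and preliminary material}

\subsection{Notation}

We write $\deg(v)$ for the degree of a vertex, $N(v)$ for its neighborhood, and $\Delta(G)$ for the maximum degree of $G$. For $S\subseteq V(G)$, $\Delta(S)$ is the largest degree in $G$ of a vertex of $S$. The subgraph induced by $S$ is $G[S]$, and the bipartite subgraph between disjoint sets $X$ and $Y$ is $G[X,Y]$. The \emph{density} of a graph $H$ is $e(H)/|V(H)|$, which is half its average degree. Copies need not be induced. A coloring of edges is \emph{$H$-free} if it has no monochromatic copy of $H$. We put $[n]=\{1,\dots,n\}$, and $\log$ is the natural logarithm.

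\subsection{Preliminary material}

We need two standard probabilistic tools (see \cite[Corollary 5.1.2]{AS} and \cite[Theorem 4.4]{MU}).

\begin{lemma}[Local lemma]\label{lem:lll}
Consider finitely many events, each of probability at most $p$ and each mutually independent of all but at most $z-1$ of the others. If $\mathrm{e}pz\leq 1$, then with positive probability none of them occurs.
\end{lemma}

\begin{lemma}[Chernoff's inequality]\label{lem:chernoff}
If $\xi$ is a binomial random variable, $w>0$, and $w\geq 6\EE[\xi]$, then $\PP(\xi\geq w)\leq 2^{-w}$.
\end{lemma}

The next lemma is folklore. It deals with the parts of a host in which all degrees are small.

\begin{lemma}\label{lem:low}
Let $q\geq 2$ be an integer, let $s\geq 1$, and suppose that $H$ has a subgraph of density at least $s$. Then every graph $G$ with $\Delta(G)\leq q^s/50$ has an $H$-free $q$-coloring.
\end{lemma}

\begin{proof}
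Choose a connected subgraph $F$ of $H$ with $v$ vertices and $f\geq sv$ edges; note that $v\geq 3$. Color the edges of $G$ independently and uniformly at random. A given copy of $F$ is monochromatic with probability $q^{1-f}$. Each edge of $G$ lies in at most $2f\Delta(G)^{v-2}$ copies of $F$, so each copy shares an edge with at most $2f^2\Delta(G)^{v-2}$ copies, itself included. Since $\Delta(G)^{v-2}\leq q^{f-2}50^{2-v}$, we have
\[\mathrm{e}\cdot q^{1-f}\cdot 2f^2\Delta(G)^{v-2}\leq 2\mathrm{e}\binom{v}{2}^2 50^{2-v}<1,\]
and Lemma \ref{lem:lll} applies.
\end{proof}

For completeness we include the upper bound for complete bipartite graphs. The argument is that of \cite{EFRS}, with $r$ colors in place of two.

\begin{proposition}\label{prop:upper}
For all $r\geq 2$ and $k,t\geq 1$, we have $\RH_r(K_{k,t})\leq 2k^2r^{k+1}t$.
\end{proposition}

\begin{proof}
Color the complete bipartite graph with classes $X$ and $Y$, where $|X|=2r^kt$ and $|Y|=rk^2$. By convexity, each vertex of $X$ is the center of at least $r\binom{k^2}{k}$ monochromatic stars with $k$ leaves. There are $r\binom{rk^2}{k}$ ways to choose a color and a $k$-subset of $Y$. Hence some choice is shared by at least
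\[2r^kt\binom{k^2}{k}\Big/\binom{rk^2}{k}\geq 2t\prod_{i=0}^{k-1}\Big(1-\frac{i}{k^2}\Big)\geq t\]
of these stars, which gives a monochromatic $K_{k,t}$.
\end{proof}

\section{A coloring lemma for unbalanced bipartite graphs}

Let $F$ and $G$ be bipartite graphs with ordered bipartitions $(A,B)$ and $(X,Y)$. A copy of $F$ in $G$ is \emph{aligned} if it sends $A$ into $X$ and $B$ into $Y$. Both of our theorems rest on the following lemma. Its main feature is that the permitted ratio $\Delta(Y)/D$ does not deteriorate as $D$ grows.

\begin{lemma}\label{lem:main}
Let $q\geq 2$ and $k\geq 1$ be integers, and let $D\geq 10^4k^5\log^2q$. Let $F$ be a bipartite graph with bipartition $(A,B)$ in which every vertex of $A$ has degree $k$ and $|A|\geq 2D|B|>0$. Let $G$ be a bipartite graph with bipartition $(X,Y)$ such that
\[\Delta(X)\leq q^{2k}\qquad\text{and}\qquad \Delta(Y)\leq \frac{q^kD}{10^4k^4\log q}.\]
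Then one can delete at most $e(G)/q^{2k}$ edges of $G$ and $q$-color the rest so that no aligned copy of $F$ is monochromatic.
\end{lemma}

The rest of this section is devoted to the proof. Set
\[T=q^{2k}\qquad\text{and}\qquad \Lambda=\frac{q^k}{10^4k^4\log q},\]
so that $\Delta(X)\leq T$ and $\Delta(Y)\leq \Lambda D$. Some vertex of $B$ has degree at least $2D$, so if $\Lambda<1$ there is no aligned copy of $F$ at all. We may therefore assume that $\Lambda\geq 1$. In particular $q^k>6000$ and $T>10^7$.

We will randomly \emph{discard} some vertices of $G$, each with probability at most $1/T$, and delete the edges that meet them. This will be done so that each edge is deleted with probability at most $1/T$, and so that every outcome has the required coloring. Some outcome then deletes at most $e(G)/T$ edges.

\subsection{Choosing a piece of $F$}

For a $k$-set $S\subseteq B$, let $\mu(S)$ be the number of vertices $a\in A$ with $N(a)=S$. These multiplicities may vary over arbitrarily many scales. We first find a part of $F$ in which they are controlled by the number of distinct neighborhoods. For a family $\cS$ of $k$-subsets of $B$, let $\nu_{\cS}(v)$ be the number of members of $\cS$ that contain $v$.

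\begin{claim}\label{cl:piece}
There is a non-empty family $\cS$ of $k$-subsets of $B$, connected as a hypergraph on $U=\bigcup_{S\in\cS}S$, such that for every $v\in U$,
\begin{enumerate}
\item[(i)] $\sum_{S\in \cS:\,v\in S}\mu(S)\geq D$, and
\item[(ii)] $\mu(S)\geq D/\nu_{\cS}(v)^2$ for every $S\in\cS$ that contains $v$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\psi(0)=0$ and $\psi(j)=2-1/j$ for $j\geq 1$. Then $1\leq\psi(j)<2$ and $\psi(j)-\psi(j-1)\geq 1/j^2$ for all $j\geq 1$. Choose a family $\cS$ that maximizes
\[\Phi(\cS)=\sum_{S\in\cS}\mu(S)-D\sum_{v\in B}\psi(\nu_{\cS}(v)).\]
The family of all $k$-subsets of $B$ has $\Phi>|A|-2D|B|\geq 0=\Phi(\emptyset)$, so $\cS$ is non-empty.

Let $v$ belong to some member of $\cS$. Removing all the members that contain $v$ lowers the second sum by at least $\psi(\nu_{\cS}(v))\geq 1$. This cannot increase $\Phi$, so (i) holds. Removing a single member $S\ni v$ lowers the second sum by at least $1/\nu_{\cS}(v)^2$, so (ii) holds. Both properties are inherited by each connected component of $\cS$.
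\end{proof}

Fix such a family $\cS$ and write $\nu=\nu_{\cS}$. Let $p=|U|$, let $\bar\nu=k|\cS|/p$ be the average of $\nu$ over $U$, and let $A'=\{a\in A:N(a)\in\cS\}$. By (i),
\begin{equation}\label{eq:A'}
|A'|\geq Dp/k.
\end{equation}

A \emph{placement} is an injection $\phi:U\to Y$ such that for every $S\in\cS$, the set $\phi(S)$ has at least $\mu(S)$ common neighbors in $G$. Every aligned copy of $F$ restricts to a placement. Fix a vertex $u_0\in U$, and call $\phi(u_0)$ the \emph{root} of $\phi$.

\begin{claim}\label{cl:count}
Each $y\in Y$ is the root of at most $(T\bar\nu)^{2p}$ placements.
\end{claim}

\begin{proof}
As $\cS$ is connected, we can order $U$, starting from $u_0$, so that each later vertex $v$ lies in a member of $\cS$ together with an earlier vertex $u$. By (ii), $\phi(v)$ and $\phi(u)$ have at least $D/\nu(v)^2$ common neighbors. At most $\Lambda DT$ paths of length two start at $\phi(u)$. So once $\phi(u)$ is known, there are at most $\Lambda T\nu(v)^2\leq (T\nu(v))^2$ choices for $\phi(v)$. The claim follows from the inequality of arithmetic and geometric means.
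\end{proof}

\subsection{Many distinct neighborhoods}

Suppose first that $\bar\nu\geq T^{4k}$. In this case the deletions alone will destroy every aligned copy of $F$.

Mark each $k$-subset of $Y$ independently with probability $\varepsilon=1/(2T^{k+1})$. Discard a vertex $x\in X$ if $N(x)$ contains a marked set. This happens with probability at most $T^k\varepsilon=1/(2T)$.

Say that a placement $\phi$ \emph{survives} if none of the sets $\phi(S)$ with $S\in\cS$ is marked, and discard a vertex $y\in Y$ if it is the root of a surviving placement. There are $p\bar\nu/k$ distinct sets $\phi(S)$, so $\phi$ survives with probability at most $\exp(-\varepsilon p\bar\nu/k)$. We have
\[k/\varepsilon=2kT^{k+1}\leq T^{3k}\leq \bar\nu^{3/4}\qquad\text{and}\qquad (T\bar\nu)^2\leq\bar\nu^3.\]
By Claim \ref{cl:count}, and since $\bar\nu^{1/4}\geq T>10^7$, the probability that $y$ is discarded is at most
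\[\Big(\bar\nu^3\exp\big(-\bar\nu^{1/4}\big)\Big)^p\leq \frac{1}{\bar\nu}\leq\frac{1}{2T}.\]
So each edge is deleted with probability at most $1/T$.

Suppose that an aligned copy of $F$ remains, and let $\phi$ be its placement. Each set $\phi(S)$ with $S\in\cS$ lies in the neighborhood of a vertex of $X$ that was not discarded, so it is not marked. Thus $\phi$ survives and its root was discarded, a contradiction. The remaining edges can therefore be colored arbitrarily.

\subsection{Few distinct neighborhoods}

Now suppose that $\bar\nu<T^{4k}$. By Claim \ref{cl:count}, each vertex of $Y$ is the root of at most
\begin{equation}\label{eq:few}
T^{(8k+2)p}\leq q^{20k^2p}
\end{equation}
placements. Let $M=\lfloor q^k/6\rfloor$ and $w=6\Lambda D/M$. Since $q^k/12\leq M\leq q^k/6$, the lower bound on $D$ gives
\begin{equation}\label{eq:w}
36k\log q\leq \frac{36D}{10^4k^4\log q}\leq w\leq \frac{72D}{10^4k^4\log q}.
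\end{equation}

Choose a labeling $g:X\to[M]$ and a function $\chi:[M]\times Y\to[q]$, with all values independent and uniformly random. Give the edge $xy$, where $x\in X$ and $y\in Y$, the color $\chi(g(x),y)$.

Call $y\in Y$ \emph{overloaded} if more than $w$ of its neighbors have the same label. The number of neighbors of $y$ with a given label is binomial with mean at most $w/6$. By Lemma \ref{lem:chernoff} and \eqref{eq:w},
\begin{equation}\label{eq:over}
\PP(y\text{ is overloaded})\leq M2^{-w}\leq Mq^{-3k}\leq \frac{1}{2T}.
\end{equation}

Call a placement $\phi$ \emph{dangerous} for a color $\kappa\in[q]$ if there is a function $\gamma:A'\to[M]$ such that
\begin{enumerate}
\item[(a)] $\chi(\gamma(a),\phi(v))=\kappa$ for all $a\in A'$ and $v\in N(a)$, and
\item[(b)] for each $v\in U$ and $i\in[M]$, at most $w$ neighbors $a\in A'$ of $v$ have $\gamma(a)=i$.
\end{enumerate}
There are too many functions $\gamma$ for a union bound. Instead we show that a single such function produces a large number of short certificates.

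\begin{claim}\label{cl:danger}
A given placement $\phi$ is dangerous for a given color $\kappa$ with probability at most $q^{-24k^2p}$.
\end{claim}

\begin{proof}
Let $j=\lceil |A'|/(2kw)\rceil$. By \eqref{eq:A'} and \eqref{eq:w},
\[j\geq \frac{Dp}{2k^2w}\geq \frac{10^4}{144}k^2p\log q\geq 24k^2p\log q.\]
A \emph{certificate} is a sequence $(a_1,i_1),\dots,(a_j,i_j)$ of elements of $A'\times[M]$ such that the sets $\{i_h\}\times\phi(N(a_h))$, for $h\in[j]$, are pairwise disjoint and $\chi$ takes the value $\kappa$ on all of them. These sets contain $kj$ pairs in total, so the expected number of certificates is at most $(|A'|Mq^{-k})^j$.

Suppose that $\gamma$ satisfies (a) and (b). Choose $a_1,\dots,a_j$ in turn and put $i_h=\gamma(a_h)$. By (a), we obtain a certificate provided that no two terms of the sequence have both the same value of $\gamma$ and a common neighbor in $F$. By (b), each earlier choice rules out at most $kw$ vertices of $A'$, itself included. Since $(j-1)kw<|A'|/2$, there are at least $|A'|/2$ options at each step, and hence at least $(|A'|/2)^j$ certificates.

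By Markov's inequality, this happens with probability at most
\[(2Mq^{-k})^j\leq 3^{-j}\leq q^{-24k^2p}.\qedhere\]
\end{proof}

Discard a vertex $y\in Y$ if it is overloaded or is the root of a placement that is dangerous for some color. By \eqref{eq:few} and Claim \ref{cl:danger}, the second event has probability at most
\[q\cdot q^{20k^2p}\cdot q^{-24k^2p}\leq q^{-3k}\leq \frac1{2T}.\]
No vertex of $X$ is discarded, so by \eqref{eq:over} each edge is deleted with probability at most $1/T$.

Suppose that the remaining edges contain an aligned copy of $F$ in color $\kappa$. Let $\phi$ be its placement, and for $a\in A'$ let $\gamma(a)$ be the label of the image of $a$. Then (a) holds. No vertex of $\phi(U)$ is overloaded, so (b) holds too. Thus $\phi$ is dangerous for $\kappa$ and its root was discarded, a contradiction. This completes the proof of Lemma \ref{lem:main}. \qed

\section{A lower bound for connected graphs}

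\begin{proof}[Proof of Theorem \ref{thm1}]
Let $C$ be a sufficiently large absolute constant and let $c=1/(8C)$. Let $H$ have $n$ vertices and density $s=d/2\geq 1$, so that $m=sn$. Since $\RH_r(H)\geq m$, we may assume that $cr>1$. Put $q=\lfloor r/4\rfloor$, and note that $q\geq r/8>C$.

Let $G$ be a graph with $e(G)\leq (cr)^sm\leq (q/C)^sm$. We will give $G$ an $H$-free coloring using three disjoint palettes $P_1,P_2,P_3$ of $q$ colors each and two further colors. This is at most $r$ colors in all.

Let $L=q^s/50$, let $Y=\{v\in V(G):\deg(v)>L\}$, and let $X=V(G)\setminus Y$. Then
\begin{equation}\label{eq:Y}
|Y|\leq \frac{2e(G)}{L}\leq 100sC^{-s}n<\frac n2.
\end{equation}
By Lemma \ref{lem:low}, $G[X]$ has an $H$-free coloring from $P_1$. By \eqref{eq:Y}, $G[Y]$ contains no copy of $H$, so we give it the first further color. It remains to color $G[X,Y]$. If $H$ is not bipartite, one color from $P_2$ suffices.

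So let $H$ have bipartition $(A,B)$ with $|A|\geq |B|=b$. We have $b\geq 2$, since $H$ contains a cycle. As $H$ is connected and $|A|\geq n/2>|Y|$,
\begin{equation}\label{eq:aligned}
\text{every copy of $H$ in $G[X,Y]$ sends $A$ into $X$ and $B$ into $Y$.}
\end{equation}

Let $\delta=m/b$ and $\Delta=4\delta q^{s-1}C^{-s}$, and let $Z=\{y\in Y:\deg(y)>\Delta\}$. Then
\[|Z|\leq \frac{2e(G)}{\Delta}\leq \frac{qb}{2}\leq q(b-1).\]
Split $Z$ into $q$ sets of size at most $b-1$, and give the edges between $X$ and the $i$th set the $i$th color of $P_2$. By \eqref{eq:aligned}, none of these colors contains a copy of $H$.

We are left with $G'=G[X,Y\setminus Z]$. If $Z=Y$ we are done, so assume otherwise. Then $L<\Delta$, which gives $\Delta(G')\leq\Delta$ and $\delta>qC^s/200$. Setting $\ell=\log_2\delta$, we obtain
\begin{equation}\label{eq:ell}
\ell\geq\max\{s,\log_2q,\log_2C\}\qquad\text{and}\qquad 50\Delta\leq \delta q^s\leq q^{2\ell}.
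\end{equation}
In particular, $\ell$ is as large as we wish.

\medskip
\noindent\textbf{Case 1} ($H$ has a subgraph of density at least $2\ell$). By \eqref{eq:ell} and Lemma \ref{lem:low}, $G'$ has an $H$-free coloring from $P_3$.

\medskip
\noindent\textbf{Case 2} (every subgraph of $H$ has density less than $2\ell$). Let $A^*$ be the set of vertices of $A$ of degree greater than $4\ell$, and let $m^*$ be the number of edges that meet $A^*$. Then $m^*\leq 2\ell(|A^*|+b)\leq m^*/2+2\ell b$. Hence
\[m^*\leq 4\ell b=\frac{4\ell sn}{\delta}\leq \frac{4\ell^2}{2^\ell}n\leq \frac n4.\]

Let $N_k$ be the number of vertices of $A$ of degree at least $k$, so that $\sum_{k\geq 1}N_k=m$. Let $k_0=\lceil s-1/2\rceil$. Then $k_0-1<s-1/2$ and $k_0\geq 2s/3$. It follows that
\[\sum_{k_0\leq k\leq 4\ell}N_k\geq m-(k_0-1)n-m^*\geq \frac n4=\frac{m}{4s},\qquad\text{while}\qquad \sum_{k\geq k_0}\frac1{k^2}<\frac{2}{k_0}\leq\frac3s.\]
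So there is a positive integer $k$ with
\begin{equation}\label{eq:k}
s-\frac12\leq k\leq 4\ell\qquad\text{and}\qquad N_k\geq \frac{m}{12k^2}.
\end{equation}

Let $F$ be the subgraph of $H$ formed by $B$, the $N_k$ vertices of $A$ of degree at least $k$, and exactly $k$ edges at each of the latter. Let $D=\delta/(24k^2)$, so that $N_k\geq 2Db$. We check the other hypotheses of Lemma \ref{lem:main} for $F$ and $G'$. By \eqref{eq:ell} and \eqref{eq:k},
\[24\cdot10^4k^7\log^2q\leq 24\cdot 10^4(4\ell)^7\ell^2\leq 2^\ell=\delta,\]
so $D\geq 10^4k^5\log^2q$. Every vertex of $X$ has degree at most $L\leq q^{2k}$. Finally, $q>C$ and $s\leq k+1/2$, so every vertex of $Y\setminus Z$ has degree at most
\[\Delta=\frac{96k^2D}{q}\Big(\frac qC\Big)^s\leq \frac{96k^2}{C^k\sqrt q}\,q^kD\leq \frac{q^kD}{10^4k^4\log q}.\]
The last step uses $\log q\leq\sqrt q$ and the fact that $C$ is large.

By Lemma \ref{lem:main}, we can color all but at most $e(G)/q^{2k}<m$ edges of $G'$ from $P_3$ so that no aligned copy of $F$ is monochromatic. By \eqref{eq:aligned}, this coloring is $H$-free. The leftover edges are too few to contain $H$, and they receive the second further color.
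\end{proof}

\section{A lower bound for arbitrary graphs}

When $H$ is disconnected we no longer have \eqref{eq:aligned}, and with three colors there are no spare palettes. We will use $r-1$ colors on the bulk of the host and a single color on everything else.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $c\leq 1/128$ be a sufficiently small positive constant. Put $q=r-1$ and $k=\lfloor d/2\rfloor$. We use induction on $n=|V(H)|$. Since $\RH_r(H)\geq m$, we may assume that $cd^{-2}q^{(d-2)/4}>1$. Then $q^{k/2}\geq q^{(d-2)/4}>1/c$, so $q^k$ is as large as we wish. Note that $k$ and $\log q$ are both at most $\log_2(q^k)$.

Let $W$ be the set of vertices of $H$ of degree at least $k$, and let $N=|W|$. The graph $H[W]$ has at least $m-(k-1)n\geq n=2m/d$ edges. Suppose that $N<m/d^2$. Then $N<n$, and $H[W]$ has average degree $d'>4d$. Since $q^{d'}$ is large, we have $q^{(d'-d)/4}\geq q^{3d'/16}\geq (d')^2$. By induction,
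\[\RH_r(H)\geq \RH_r(H[W])\geq \frac{c}{(d')^2}q^{(d'-2)/4}\cdot\frac{2m}{d}\geq \frac{c}{d^2}q^{(d-2)/4}m.\]
So we may assume that $N\geq m/d^2$.

Let $L=q^{k/2}/8$, and let $G$ be a graph with $e(G)\leq cd^{-2}q^{(d-2)/4}m$. Then
\begin{equation}\label{eq:eG}
e(G)\leq cq^{k/2}N\leq \frac{LN}{16}.
\end{equation}
We will give $G$ an $H$-free $r$-coloring.

Call a set $S\subseteq V(H)$ \emph{heavy} if at least $N/2$ vertices outside $S$ each have at least $k$ neighbors in $S$. Let $b$ be the least positive integer such that $b\geq N/4$ or $H$ has a heavy set of size $b$. Thus a set of fewer than $b$ vertices is not heavy and has size less than $N/4$. Put $D=N/(4b)$, and let
\[Y_0=\{v\in V(G):\deg(v)>L\},\qquad Z=\{v\in V(G):\deg(v)>LD\}.\]
By \eqref{eq:eG}, $|Y_0|\leq N/8$ and $|Z|\leq b/2$.

\begin{claim}\label{cl:last}
Let $E_0$ be a set of at most $N/16$ edges of $G$. Let $R$ be the subgraph of $G$ consisting of the edges in $E_0$, the edges inside $Y_0$, and the edges that meet $Z$. Then $R$ contains no copy of $H$.
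\end{claim}

\begin{proof}
Suppose that it does, and let $S$ be the set of vertices of $H$ sent into $Z$. Then $|S|<b$, so $|S|<N/4$. At most $N/4$ vertices of $G$ lie in $Y_0$ or on an edge of $E_0$. Hence at least $N/2$ vertices of $W$ are sent outside $Z$, outside $Y_0$, and off the edges of $E_0$. Every edge of $R$ at the image of such a vertex goes to $Z$. So each of these vertices has all of its neighbors, of which there are at least $k$, in $S$. Thus $S$ is heavy, contrary to $|S|<b$.
\end{proof}

In both of the cases below we choose $E_0$, give color $r$ to the edges of $R$, and color the other edges from $[q]$.

\medskip
\noindent\textbf{Case 1} ($D\leq L$). Take $E_0=\emptyset$. The graph $G-Z$ has maximum degree at most $L^2=q^k/64$, and $H$ has density at least $k$. By Lemma \ref{lem:low}, the edges outside $R$ have an $H$-free coloring from $[q]$.

\medskip
\noindent\textbf{Case 2} ($D>L$). Here $D>1$, so $Z\subseteq Y_0$ and $b<N/4$. Hence $H$ has a heavy set $B$ of size $b$. Let $A$ be the set of vertices outside $B$ with at least $k$ neighbors in $B$, and keep exactly $k$ edges from each vertex of $A$ to $B$. Then $|A|\geq N/2=2D|B|$.

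As long as some vertex of $B$ has degree less than $2D$ in this bipartite graph, remove it together with its neighbors. Each step increases $|A|-2D|B|$, so the process cannot remove everything. It ends with a subgraph $F$ of $H$, whose classes we still call $A$ and $B$, such that $|A|\geq 2D|B|>0$, every vertex of $A$ has degree $k$, and every vertex of $B$ has degree at least $2D$.

Let $X=V(G)\setminus Y_0$ and $Y=Y_0\setminus Z$. The vertices of $X$ have degree at most $L\leq q^{2k}$, and those of $Y$ have degree at most $LD$. Since $q^k$ is large,
\[10^4k^5\log^2q\leq L<D\qquad\text{and}\qquad L\leq \frac{q^k}{10^4k^4\log q}.\]
So Lemma \ref{lem:main} applies to $F$ and $G[X,Y]$. It gives a set $E_0$ of at most $e(G)/q^{2k}\leq N/16$ edges, and a coloring of the rest of $G[X,Y]$ from $[q]$ in which no aligned copy of $F$ is monochromatic. Give color $1$ to the edges inside $X$.

Suppose that some color in $[q]$ contains a copy of $F$. This copy avoids $Z$, because all edges at $Z$ have color $r$. The vertices of $B$ have degree at least $2D>L$, so they are sent into $Y$. The edges inside $Y$ have color $r$, so the vertices of $A$ are sent into $X$. The copy is therefore an aligned monochromatic copy in $G[X,Y]$, a contradiction.

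In both cases, no color in $[q]$ contains $H$, and by Claim \ref{cl:last} neither does color $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $r\geq 3$ we have $r-1\geq r^{0.6}$. So Theorem \ref{thm2} gives $f_r(d)\geq r^{d/8}$ once $d$ exceeds an absolute constant. Let $k=\lfloor d/2\rfloor+1$. For large $t$, the graph $K_{k,t}$ has average degree at least $d$, and Proposition \ref{prop:upper} gives
\[f_r^*(d)\leq 2kr^{k+1}\leq (d+2)r^{d/2+2}.\]
Finally, Theorem \ref{thm1} gives $f^*_r(d)\geq (cr)^{d/2}$ when $cr\geq 1$, and the last statement follows.
\end{proof}

\section{Conclusion and open problems}\label{sec:con}

The proof of Theorem \ref{thm2} excludes just one subgraph of $H$ from each of the first $r-1$ colors. This is enough because the high-degree part of the host has a color of its own. With two colors, that part must share a color with the rest, and it may supply the missing subgraph. One would then need to exclude a substantial proportion of $H$ at once. We do not see how to do this with an exponential bound when $H$ consists of many non-isomorphic components.

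\begin{problem}
Is there a constant $\varepsilon>0$ such that $f_2(d)\geq 2^{\varepsilon d}$ for all large $d$?
\end{problem}

Two gaps also remain when the number of colors is large.

\begin{problem}~
\begin{enumerate}
\item[(i)] Does the bound $\RH_r(H)\geq (cr)^{d/2}m$ hold for disconnected graphs $H$ as well?
\item[(ii)] Fix an integer $k\geq 2$. What is the supremum of the exponents $\theta$ for which $\RH_r(H)=\Omega_k(r^{\theta}m)$ holds for all connected graphs $H$ of average degree at least $2k-1/\log r$? Theorem \ref{thm1} and Proposition \ref{prop:upper} show that it lies between $k$ and $k+1$.
\end{enumerate}
\end{problem}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. H. Spencer. \emph{The Probabilistic Method}. Fourth edition, Wiley, 2016.

\bibitem{B} J. Beck. On size Ramsey number of paths, trees and circuits. II. In \emph{Mathematics of Ramsey Theory}, pages 34--45. Springer, 1990.

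\bibitem{BLS} C. Beke, A. Li, and J. Sahasrabudhe. The multicolour size Ramsey number of a path. arXiv:2511.16656.

\bibitem{Bl} T. F. Bloom. Erd\H{o}s problems. \url{https://www.erdosproblems.com}.

\bibitem{CFW} D. Conlon, J. Fox, and Y. Wigderson. Three early problems on size Ramsey numbers. \emph{Combinatorica}, 43:743--768, 2023.

\bibitem{D} L. DeBiasio. A note on the multicolor size-Ramsey numbers of connected graphs. arXiv:2404.05856.

\bibitem{DP} A. Dudek and P. Pra{\l}at. On some multicolor Ramsey properties of random graphs. \emph{SIAM J. Discrete Math.}, 31:2079--2092, 2017.

\bibitem{EFRS} P. Erd\H{o}s, R. J. Faudree, C. C. Rousseau, and R. H. Schelp. The size Ramsey number. \emph{Period. Math. Hungar.}, 9:145--161, 1978.

\bibitem{ER} P. Erd\H{o}s and C. C. Rousseau. The size Ramsey number of a complete bipartite graph. \emph{Discrete Math.}, 113:259--262, 1993.

\bibitem{GRR} R. L. Graham, V. R\"odl, and A. Ruci\'nski. On bipartite graphs with linear Ramsey numbers. \emph{Combinatorica}, 21:199--209, 2001.

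\bibitem{KP} R. J. Kang and G. Perarnau. Decomposition of bounded degree graphs into $C_4$-free subgraphs. \emph{European J. Combin.}, 44:99--105, 2015.

\bibitem{K} M. Krivelevich. Long cycles in locally expanding graphs, with applications. \emph{Combinatorica}, 39:135--151, 2019.

\bibitem{MU} M. Mitzenmacher and E. Upfal. \emph{Probability and Computing}. Second edition, Cambridge University Press, 2017.

\end{thebibliography}

\end{document}
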